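\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ind}{ind}
\newcommand{\seq}[1]{\langle #1 \rangle}
\newcommand{\res}{\mathord{\restriction}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}
\newtheorem*{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{quest}{Question}[section]

\title{Small ultrafilter bases without P-points}
\author{Claude}
\date{Autonomous unpublished manuscript}

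\begin{document}

\begin{abstract}
We show that it is consistent that some ultrafilter on $\omega$ is generated by $\aleph_1$ sets while there are no P-points. This answers a question of Nyikos. The ultrafilter comes from the ground model and survives a countable support iteration that destroys every P-point. Over $L$, the resulting model also has a $\Pi^1_1$ ultrafilter base. On the other hand, we observe in ZFC that a coanalytic ultrafilter base implies the existence of a P-point or of a Q-point.
\end{abstract}
\maketitle

\section{Introduction}

There are two well-studied ways in which a base for an ultrafilter on $\omega$ can be simple. It can have small cardinality, which leads to the ultrafilter number $\mathfrak{u}$, the least size of such a base (see \cite{Blass}). Or it can have low projective complexity, as in \cite{Schilhan1} and \cite{Schilhan2}. In both cases the standard examples come from P-points, and in this paper we ask whether this is necessary. Filters live on $\omega$, are proper, and contain the cofinite sets unless we say otherwise. We write $x \subseteq^* y$ when $x \setminus y$ is finite. A \emph{pseudointersection} of a family $\mathcal{A}$ is an infinite $x$ with $x \subseteq^* y$ for all $y \in \mathcal{A}$. A filter is a \emph{P-filter} if it contains a pseudointersection of each of its countable subfamilies, and a \emph{P-point} is an ultrafilter that is a P-filter. A \emph{Q-point} is an ultrafilter that contains a selector for every partition of $\omega$ into finite sets.

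Shelah proved that there may be no P-points (see \cite{Wimmers}, \cite[VI.4]{Shelah}), and Chodounsk\'y and Guzm\'an showed that there are none in Silver extensions (\cite{CG}, see also \cite{CGV}). In these models $\mathfrak{u} > \aleph_1$, and there are good reasons to expect that $\mathfrak{u} = \aleph_1$ produces a P-point. An ultrafilter generated by fewer than $\mathfrak{d}$ sets is a P-point \cite{Ketonen}. The parametrized diamond $\diamondsuit(\mathfrak{r})$, which holds in the usual definable iterations with $\mathfrak{u} = \aleph_1$, yields a P-point of character $\aleph_1$ \cite{MHD}. And the usual way to keep $\mathfrak{u}$ small in a countable support iteration is the theorem of Blass and Shelah on preserving P-points \cite{BS}.

Nyikos asked whether there can be an ultrafilter of character $\aleph_1$ but no P-point (see \cite{Shelah980}). In \cite{Shelah980}, Shelah constructs ultrafilters that are very far from P-points, as the first part of a program aimed at this consistency result. To our knowledge the program has not been completed. In Section~\ref{sec:ultrafilter} we will prove:

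\begin{thm}\label{thm:main}
Assume $\diamondsuit$ and $2^{\aleph_1} = \aleph_2$. There are an ultrafilter $\cU$ and a proper, $\omega^\omega$-bounding, $\aleph_2$-cc poset forcing that $\cU$ generates an ultrafilter and that there are no P-points. In particular, it is consistent that $\mathfrak{u} = \aleph_1$ and there are no P-points.
\end{thm}

The proof gives more. Recall from \cite{Baumgartner} that an ultrafilter is \emph{nowhere dense} if every $g \colon \omega \to 2^\omega$ maps one of its members to a nowhere dense set.

\begin{thm}\label{thm:closure}
In the model of Theorem~\ref{thm:main}, for every $g \colon \omega \to 2^\omega$ there is $A \in \cU$ so that $g[A]$ has countable closure. In particular, the existence of a nowhere dense ultrafilter does not imply that of a P-point.
\end{thm}

Schilhan \cite{Schilhan1} constructed $\Pi^1_1$ bases for a P-point and for a Q-point in $L$, and showed that there is no projective ultrafilter after iterating Silver forcing $\omega_1$ times. In \cite{Schilhan2} he showed that a $\Pi^1_1$ ultrafilter base is compatible with $\mathfrak{u} = \aleph_2$. In Section~\ref{sec:coanalytic} we will see that P-points are not needed for definable bases either:

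\begin{thm}\label{thm:pi11}
There is a forcing extension of $L$ with no P-points in which an ultrafilter of character $\aleph_1$ has a $\Pi^1_1$ base.
\end{thm}

One cannot get rid of the Q-points as well. Let $\mathfrak{u}_B$ be the Borel ultrafilter number of \cite{Schilhan1}, the least number of Borel sets whose union is an ultrafilter.

\begin{thm}\label{thm:zfc}
$\min\{\mathfrak{u},\mathfrak{d}\} \leq \mathfrak{u}_B$. If there is a $\mathbf{\Pi}^1_1$ ultrafilter base, then there is a P-point or a Q-point.
\end{thm}

Let us describe the proof of Theorem~\ref{thm:main}. We destroy the P-points one at a time. Each proper initial segment of the iteration preserves many ultrafilters, but which ones depends on the segment, and $\cU$ has to be fixed in advance. We build $\cU$ as an increasing union of $\omega_1$ filters. At a limit stage $\delta$, a $\diamondsuit$-sequence guesses the traces on a countable model $M$ of ultrafilters $\cU_\xi$ that extend the earlier filters and are preserved by some initial segment. We then take a limit of these traces along a ladder on $\delta$. A new set $X$ is decided by each $\cU_\xi$, and the difficulty is to make these decisions agree along the ladder. For this we take the limit with respect to a filter that depends on $\delta$. The filters for different $\delta$ are chosen so that a P-point can interfere with at most one of them. By elementarity, no P-point known to $M$ interferes with the one used at $\delta = M \cap \omega_1$.

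Section~\ref{sec:selective} provides these filters. Section~\ref{sec:destroy} treats the forcing that destroys a P-point. It is a variant of the tree forcings in \cite[VI.5 and XVIII.4]{Shelah}, and the argument there is essentially Shelah's. Section~\ref{sec:preserve} contains the preservation theorem, whose limit step is modelled on that of \cite{BS}. The use of well-founded trees to approximate a non-P-point also appears in \cite{Shelah980}, although we use no results from that paper.

\section{Selective filters}\label{sec:selective}

For a filter $\cF$, we write $\cF^+$ for the family of \emph{$\cF$-positive} sets, those meeting every member of $\cF$. For $E \in \cF^+$, we let $\cF|E$ be the filter generated by $\cF$ and $E$. The letter $f$ always denotes a strictly increasing function from $\omega$ to $\omega$, and $f^n$ is its $n$-th iterate.

\begin{definition}
Two numbers $a,b$ are \emph{$f$-close} if $a \leq f(b)$ and $b \leq f(a)$. A set is \emph{$f$-sparse} if no two distinct elements of it are $f$-close. A filter is \emph{selective} if it is a P-filter and contains an $f$-sparse set for every $f$. Two filters $\cV$ and $\cS$ are \emph{far} if for every $f$ there are $A \in \cV$ and $B \in \cS$ so that no element of $A$ is $f$-close to an element of $B$.
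\end{definition}

Selective filters need not be ultrafilters. Being far is a convenient form of not being nearly coherent. If $\cF$ is selective, then so is every P-filter extending it, and in particular every $\cF|E$.

\begin{lemma}\label{lem:one}
Let $\cF$ be selective and let $\cF_0,\cF_1 \supseteq \cF$ be filters containing disjoint sets $E_0,E_1$ respectively. Then every ultrafilter $\cV$ is far from $\cF_0$ or from $\cF_1$.
\end{lemma}

\begin{proof}
Otherwise a single $f$ witnesses both failures. Let $B \in \cF$ be $f^2$-sparse. For $i<2$, the set of numbers that are $f$-close to an element of $B \cap E_i$ belongs to $\cV$, since its complement cannot. So some number is $f$-close both to some $b_0 \in B \cap E_0$ and to some $b_1 \in B \cap E_1$. But then $b_0$ and $b_1$ are distinct and $f^2$-close.
\end{proof}

\begin{lemma}\label{lem:F}
Assume CH. There is a selective filter $\cF$ so that:
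\begin{enumerate}[(i)]
\item Every decreasing sequence $\seq{X^n : n \in \omega}$ in $\cF^+$ has two disjoint pseudointersections in $\cF^+$.
\item There is an almost disjoint family $\{E_\delta : \delta < \omega_1\} \subseteq \cF^+$.
\item Every $E \in \cF^+$ belongs to $2^{\aleph_1}$ many P-points extending $\cF$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_\eta$ and $\seq{X^n_\eta : n \in \omega}$, for $\eta < \omega_1$, list all strictly increasing functions and all decreasing sequences of subsets of $\omega$. We construct a $\subseteq^*$-decreasing sequence $\seq{B_\eta : \eta < \omega_1}$. Along the way we \emph{reserve} certain sets, each of which will have infinite intersection with every $B_\eta$. Initially only $\omega$ is reserved.

At stage $\eta$ there are countably many reserved sets. By diagonalizing, we find an $f_\eta$-sparse pseudointersection $B_\eta$ of the earlier $B_\xi$ that has infinite intersection with each of them. If $X^n_\eta \cap B_\eta$ is infinite for all $n$, we reserve two disjoint subsets of $B_\eta$ that are pseudointersections of $\seq{X^n_\eta : n \in \omega}$. Let $\cF$ be generated by the $B_\eta$ and the cofinite sets. Then $\cF$ is selective and all reserved sets are positive, so (i) holds.

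For (ii), use (i) to build a Cantor scheme of positive sets, and take positive pseudointersections along $\aleph_1$ of its branches.

For (iii), use (i) to choose positive sets $H_s \subseteq E$ for $s \in 2^{<\omega_1}$ that are $\subseteq^*$-decreasing along branches. Arrange that $H_{s^\frown 0}$ and $H_{s^\frown 1}$ are disjoint, and that each of them is contained in or disjoint from the $|s|$-th set in a fixed enumeration of $\mathcal{P}(\omega)$. The cofinal branches generate distinct P-points. These consist of positive sets, so they extend $\cF$.
\end{proof}

The next lemma is standard.

\begin{lemma}\label{lem:cover}
Let $V'$ be a proper, $\omega^\omega$-bounding extension of $V$. Let $\seq{\cG_m : m \in \omega} \in V$ be a sequence of possibly principal filters, and let $\seq{A_m : m \in \omega} \in V'$ with $A_m \in \cG_m$. Then there is $\seq{A'_m : m \in \omega} \in V$ with $A'_m \in \cG_m$ and $A'_m \subseteq A_m$.
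\end{lemma}

\begin{proof}
By properness, all $A_m$ lie in a set that is countable in $V$. By bounding, there is in $V$ a sequence of finite sets $a_m \subseteq \cG_m$ with $A_m \in a_m$. Put $A'_m = \bigcap a_m$.
\end{proof}

It follows that in such an extension a P-filter generates a P-filter, a selective filter generates a selective filter, and far filters generate far filters. We will not distinguish between a filter and the one it generates when we speak of these properties.

\section{Destroying P-points}\label{sec:destroy}

We consider nonempty trees $T \subseteq \bigcup_{n \in \omega} \prod_{k<n} 2^k$ without terminal nodes. Thus the $k$-th entry of a node is a binary sequence of length $k$. For $t \in T$, let $T[t]$ be the tree of all nodes of $T$ comparable with $t$.

\begin{definition}
For $j \in \omega$, let $A_j(T)$ be the set of $k \geq j$ so that for every $t \in T$ of length $k$ and every $u \in 2^j$ there is $v \in 2^k$ with $u \subseteq v$ and $t^\frown \seq{v} \in T$. For a P-filter $\cV$, the forcing $\bQ(\cV)$ consists of the trees $T$ with $A_j(T) \in \cV$ for all $j$, ordered by inclusion. We write $x$ for the generic branch.
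\end{definition}

If $T$ is a condition, then so is $T[t]$. More generally, if we choose a condition below $T[t]$ for each of the finitely many $t \in T$ of length $l$, then their union is a condition that agrees with $T$ up to length $l$.

\begin{lemma}\label{lem:kill}
Let $\cV$ be a P-filter and suppose that $\bQ(\cV) * \dot{\mathbb{R}}$ is $\omega^\omega$-bounding. Then $\bQ(\cV) * \dot{\mathbb{R}}$ forces that no P-point extends $\cV$.
\end{lemma}

\begin{proof}
Suppose that some condition forces $\dot\cW \supseteq \cV$ to be a P-point. In the extension let $X_{i,c} = \{k > i : x(k)(i) = c\}$ for $i \in \omega$ and $c<2$. There is $c$ so that $X_{i,c} \in \cW$ for infinitely many $i$, and these sets have a pseudointersection $X \in \cW$. By bounding, we find $c$, increasing sequences $\seq{j_n : n \in \omega}$ and $\seq{k_n : n \in \omega}$ in the ground model, and a stronger condition $(T,\dot r)$ forcing that $\dot X \in \dot\cW$ and
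$$\forall n\ \exists i \in [j_n,j_{n+1})\ (\dot X \setminus k_n \subseteq \dot X_{i,c}).$$

Let $A \in \cV$ be a pseudointersection of the sets $A_j(T)$. Increasing the $k_n$, we may assume that $A \setminus k_n \subseteq A_{j_{n+1}}(T)$. Let $T'$ consist of those $t \in T$ for which $t(k)(i) = 1-c$ whenever $k < |t|$, $k \in A \cap [k_n,k_{n+1})$ and $i \in [j_n,j_{n+1})$. Then $T'$ has no terminal nodes and $A \cap [k_n,k_{n+1}) \subseteq A_{j_n}(T')$ for all $n$. So $T'$ is a condition. But $(T',\dot r)$ forces that $\dot X \cap A \subseteq k_0$, although both sets are in $\dot\cW$.
\end{proof}

\section{A preservation theorem}\label{sec:preserve}

In this section $M$ is a countable elementary submodel of a large $H(\theta)$, $\cS$ is a selective filter and $\bar\xi = \seq{\xi_m : m \in \omega}$ is a sequence of elements of $M \cap \omega_1$. We do not assume that $\cS$ or $\bar\xi$ belongs to $M$.

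\begin{definition}
We say that $\bar\xi$ \emph{$\cS$-converges over $M$} if for every $Y \in M$, either $\{m : \xi_m \in Y\}$ or its complement is in $\cS$. Let $\bQ \in M$ be a poset. A $V$-generic filter $G \subseteq \bQ$ is \emph{good} if it is $M$-generic and $\bar\xi$ converges over $M[G]$ with respect to the filter generated by $\cS$. A condition is \emph{good} if it forces that the generic filter is good.
\end{definition}

Suppose that $\bar\xi$ $\cS$-converges over $M$, that $\bQ \in M$, and that $\dot Y_i \in M$, for $i \in \omega$, are $\bQ$-names for subsets of $\omega_1$. For $c \in 2^j$, let $\dot Y^c$ name the set of $\xi < \omega_1$ so that for all $i<j$, $\xi \in \dot Y_i$ iff $c(i) = 1$. For $p \in \bQ \cap M$ put
$$B(p,c) = \{m \in \omega : \exists p' \leq p\ (p' \Vdash \xi_m \in \dot Y^c)\}.$$
Either this set or its complement is in $\cS$, and by elementarity the witnesses $p'$ can be found in $M$. We say that $p$ \emph{chooses} $c \in 2^j$ if
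\begin{enumerate}[(a)]
\item $B(p',c) \in \cS$ for every $p' \leq p$ in $M$, and
\item $\omega \setminus B(p,d) \in \cS$ for every $d \in 2^j$ with $d <_{\mathrm{lex}} c$.
\end{enumerate}

\begin{lemma}\label{lem:choose}
Let $p \in \bQ \cap M$ and $j \in \omega$.
\begin{enumerate}[(i)]
\item Some extension of $p$ in $M$ chooses an element of $2^j$.
\item If $p$ chooses $c \in 2^j$ and an extension of $p$ chooses $c' \in 2^{j+1}$, then $c \leq_{\mathrm{lex}} c' \res j$.
\item If $p$ chooses $c$, there are $B \in \cS$ and a decreasing sequence $\seq{p^k : k \in \omega}$ in $\bQ \cap M$ so that $p^0 = p$ and $p^k \Vdash \xi_m \in \dot Y^c$ for all $m \in B \cap k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The sets $B(p,c)$ shrink as $p$ is extended. So after finitely many extensions in $M$, every $c \in 2^j$ either satisfies (a) or has $\omega \setminus B(p,c) \in \cS$. The sets $B(p,c)$ cover $\omega$, so some $c$ satisfies (a). Take the least one.

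(ii) If $p' \leq p$ chooses $c'$, then $B(p,c' \res j) \supseteq B(p',c') \in \cS$. Now use (b).

(iii) Fix an injection $\ind \colon \bQ \cap M \to \omega$. As $\cS$ is a P-filter, there are $B \in \cS$ and $f$ so that the following holds whenever $p' \leq p$ is in $M$ and $\ind p' \leq n$. First, $B \setminus f(n) \subseteq B(p',c)$. Second, every $m \leq n$ in $B(p',c)$ has a witness of index at most $f(n)$. Shrink $B$ so that it is $f^2$-sparse and $\min B \geq f(\ind p)$.

We go through $B$ in increasing order, keeping $f(\ind p') \leq m$ for the current condition $p'$ and the current $m \in B$. Then $m \in B(p',c)$, and we pass to a witness of index at most $f(m)$. The next element of $B$ is above $f^2(m)$, so we can continue.
\end{proof}

Part (ii) will be used as follows. If $c_j \in 2^j$ and $c_j \leq_{\mathrm{lex}} c_{j+1} \res j$ for all $j$, then for every $i$ the sequence $\seq{c_j \res i : j \geq i}$ is lexicographically nondecreasing, and hence eventually constant.

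\begin{lemma}\label{lem:single}
Suppose that $\bar\xi$ $\cS$-converges over $M$ and that $\cV \in M$ is a P-filter far from $\cS$. Then every $T \in \bQ(\cV) \cap M$ has a good extension $T^*$. Moreover, for every dense open $D \in M$, some finite subset of $D \cap M$ is predense below $T^*$.
\end{lemma}

\begin{proof}
Let $D_j$ and $\dot Y_j$, for $j \in \omega$, list the dense open sets and the names for subsets of $\omega_1$ that lie in $M$. Fix an injection $\ind \colon \bQ(\cV) \cap M \to \omega$ with $\ind T = 0$.

For every condition $R \in M$ and every $j$, fix $R^j \leq R$ in $D_j \cap M$ choosing some $c(R,j) \in 2^j$. Let $C(R,j) = B(R^j, c(R,j)) \in \cS$. For $m \in C(R,j)$, fix $R^{j,m} \leq R^j$ in $M$ forcing $\xi_m \in \dot Y^{c(R,j)}$. For all other $m$ let $R^{j,m} = R^j$. Put
$$\Phi(R,j,l,m) = \bigcup \{ (R[t])^{j,m} : t \in R,\ |t| = l \}.$$
This is a condition in $M$ that extends $R$ and agrees with it up to length $l$.

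Since $\cV$ and $\cS$ are P-filters, there are $A \in \cV$, $B \in \cS$ and $f$ with $f(0) > 0$ so that whenever $\ind R, j, l, m \leq n$,
\begin{enumerate}
\item $A \setminus f(n) \subseteq A_j(R)$,
\item $B \setminus f(n) \subseteq C(R[t],j)$ for all $t \in R$ of length $l$,
\item $\ind \Phi(R,j,l,m) \leq f(n)$.
\end{enumerate}
Shrink $A$ and $B$ so that $B$ is $f^3$-sparse, $\min B > f^3(0)$, and no element of $A$ is $f^3$-close to an element of $B$. Let $\seq{m_j : j \in \omega}$ enumerate $B$ increasingly, and let $l_j$ be least with $(A \cup B) \cap m_j \subseteq l_j$. Then $j \leq l_j$ and $f^2(l_j) \leq m_j < l_{j+1}$. Define
$$T_0 = T, \qquad T_{j+1} = \Phi(T_j,j,l_j,m_j), \qquad T^* = \bigcap_{j \in \omega} T_j.$$
By induction, $\ind T_j \leq f(l_j)$. Indeed, if this holds for $j$, then (3) gives $\ind T_{j+1} \leq f(m_j) \leq f(l_{j+1})$. By (2), it follows that $m_j \in C(T_j[t],j)$ for all $t \in T_j$ of length $l_j$.

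The tree $T^*$ agrees with $T_j$ up to length $l_j$. Let $k \in A$ with $m_j < k < m_{j+1}$. Then $k > f^2(m_j)$, so $k \in A_j(T_{j+1})$ by (1). Since $k < l_{j+1}$, also $k \in A_j(T^*)$. The sets $A_j(T^*)$ decrease with $j$, so each of them almost contains $A$. Thus $T^*$ is a condition.

For $t \in T^*$ of length $l_j$ we have $T^*[t] \leq (T_j[t])^{j,m_j} \in D_j \cap M$. This proves the last assertion and shows that $T^*$ is $M$-generic. Now let $G \ni T^*$ be generic with branch $x$, and put $R_j = T_j[x \res l_j]$ and $c_j = c(R_j,j)$. Then $R_{j+1} \leq R_j^{j,m_j} \in G$. So $\xi_{m_j} \in Y^{c_j}$, and $c_j \leq_{\mathrm{lex}} c_{j+1} \res j$ by Lemma~\ref{lem:choose}. Hence for every $i$ the value $c_j(i)$ is eventually constant, and $Y_i$ contains $\xi_m$ for almost all or for only finitely many $m \in B$. So $G$ is good.
\end{proof}

From now on we assume CH and $2^{\aleph_1} = \aleph_2$, and we fix $\cF$ and $\seq{E_\delta : \delta < \omega_1}$ as in Lemma~\ref{lem:F}. Let $\seq{\bP_\alpha, \bQ(\dot\cV_\alpha) : \alpha < \omega_2}$ be a countable support iteration in which each $\dot\cV_\alpha$ names the filter generated by a P-point of $V[G_\beta]$, for some $\beta \leq \alpha$.

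By induction, every $\bP_\alpha$ is proper and $\omega^\omega$-bounding. At limits this is Shelah's preservation theorem (see \cite{Shelah}, \cite{Abraham}). For the successor step, Lemma~\ref{lem:one} applied in $V[G_\beta]$, together with the remark after Lemma~\ref{lem:cover}, shows that in $V[G_\alpha]$:
\begin{equation}\tag{$\dagger$}
\parbox{0.85\textwidth}{$\cV_\alpha$ is a P-filter. If two filters from $V$ extend $\cF$ and contain disjoint sets, then $\cV_\alpha$ is far from at least one of them.}
\end{equation}
In particular $\cV_\alpha$ is far from some $\cF|E_\delta$. Lemma~\ref{lem:single} with a constant sequence $\bar\xi$ then shows that $\bQ(\cV_\alpha)$ is proper and $\omega^\omega$-bounding.

The iterands have size continuum. So, as usual, $\bP_{\omega_2}$ is $\aleph_2$-cc, every real appears at some stage $\gamma < \omega_2$, and for such $\gamma$ the poset $\bP_\gamma$ has a dense subset of size $\aleph_1$ and preserves CH. By the usual bookkeeping we arrange that every P-point of every $V[G_\beta]$, $\beta < \omega_2$, generates some $\cV_\alpha$.

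\begin{lemma}\label{lem:noP}
There are no P-points in $V[G_{\omega_2}]$.
\end{lemma}

\begin{proof}
Suppose that $\cW$ is one. By the standard reflection argument (see \cite{BS}), there is $\beta < \omega_2$ so that $\cW \cap V[G_\beta]$ belongs to $V[G_\beta]$ and is a P-point there. So $\cW \supseteq \cV_\alpha$ for some $\alpha$. This contradicts Lemma~\ref{lem:kill}, applied in $V[G_\alpha]$.
\end{proof}

We write $\bP_\alpha/G_\beta$ for $\{p \in \bP_\alpha : p \res \beta \in G_\beta\}$. Recall the properness extension lemma (see \cite{Abraham}):

\begin{fact}
Let $N$ be a countable elementary model containing the iteration and $\beta \leq \alpha$. Suppose that $q$ is $(N,\bP_\beta)$-generic and forces $\dot r \in N \cap \bP_\alpha/\dot G_\beta$. Then there is an $(N,\bP_\alpha)$-generic $q'$ with $q' \res \beta = q$ that forces $\dot r \in \dot G_\alpha$.
\end{fact}

\begin{thm}\label{thm:preserve}
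Let $M$ contain the iteration and $\gamma \leq \omega_2$, and let $\bar\xi$ $\cS$-converge over $M$. Suppose that for every $\alpha \in M \cap \gamma$, every $(M,\bP_\alpha)$-generic condition forces that $\dot\cV_\alpha$ is far from $\cS$. Then every $p \in M \cap \bP_\gamma$ has a good extension.
\end{thm}

\begin{proof}
We prove the following by induction on $\alpha \in M \cap (\gamma+1)$.
\begin{equation}\tag{$*$}
\parbox{0.85\textwidth}{If $\beta \in M \cap (\alpha+1)$, $p \in M \cap \bP_\alpha$, and $r \leq p \res \beta$ is a good condition in $\bP_\beta$, then there is a good $q \leq p$ with $q \res \beta \leq r$.}
\end{equation}
The case $\beta = 0$, $\alpha = \gamma$ is the theorem. By density, $(*)$ implies that if $G_\beta$ is good, then every $p \in M \cap \bP_\alpha/G_\beta$ has a good extension in $\bP_\alpha/G_\beta$.

The case $\beta = \alpha$ is trivial. For $\alpha = \alpha'+1 > \beta$, first find a good condition in $\bP_{\alpha'}$ by the inductive hypothesis. Then apply Lemma~\ref{lem:single} in $V[G_{\alpha'}]$ to the model $M[G_{\alpha'}]$.

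Let $\alpha > \beta$ be a limit. Fix an increasing sequence $\beta = \alpha_0 < \alpha_1 < \dots$ that is cofinal in $M \cap \alpha$ and consists of elements of $M$. Let $D_n$ and $\dot Y_n$, for $n \in \omega$, list the dense open subsets of $\bP_\alpha$ and the $\bP_\alpha$-names for subsets of $\omega_1$ that lie in $M$.

Suppose that $G_{\alpha_n}$ is good. Then Lemma~\ref{lem:choose} applies in $V[G_{\alpha_n}]$ to the model $M[G_{\alpha_n}]$, the poset $\bP_\alpha/G_{\alpha_n}$ and the names $\dot Y_i$. Note that all conditions of this poset that lie in $M[G_{\alpha_n}]$ lie in $M$. An \emph{$n$-plan below} $p' \in M \cap \bP_\alpha/G_{\alpha_n}$ is a triple $(c,B,\seq{p^k : k \in \omega})$ so that
\begin{itemize}
\item $p^0 \leq p'$ is in $D_n$ and chooses $c \in 2^n$,
\item $B \in \cS \cap V$, and $B$ and $\seq{p^k : k \in \omega}$ are as in Lemma~\ref{lem:choose}(iii).
\end{itemize}
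By that lemma there is an $n$-plan below every such $p'$.

We now bring in a second countable model $N$, elementary in a larger $H(\theta')$. It contains $M$, $\bar\xi$, $\cS$, $r$ and the sequences fixed above. Since $\cS$ is selective, there is $B^* \in \cS$ so that
\begin{itemize}
\item $B^* \subseteq^* B$ for every $B \in \cS \cap N$,
\item for every $f \in N$ there are infinitely many $k$ with $B^* \cap [k,f(k)) = \emptyset$.
\end{itemize}

\begin{claim}
There are good $(N,\bP_{\alpha_n})$-generic conditions $q_n$, with $q_0 \leq r$ and $q_{n+1} \res \alpha_n = q_n$, and $\bP_{\alpha_n}$-names for $\pi_n = (c_n,B_n,\seq{p_n^k : k \in \omega})$ and $k_n \in \omega$, so that $q_n$ forces:
\begin{enumerate}
\item $\pi_n \in N[G_{\alpha_n}]$ is an $n$-plan and $B^* \setminus k_n \subseteq B_n$.
\item If $n = 0$, then $\pi_n$ is below $p$. If $n>0$, then $k_n > k_{n-1}$ and $\pi_n$ is below $p_{n-1}^{k_n}$.
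\end{enumerate}
\end{claim}

\begin{proof}
Let $q_0 \leq r$ be $(N,\bP_\beta)$-generic, and let $\pi_0$ be any $0$-plan below $p$ in $N[G_\beta]$. Then $B_0 \in \cS \cap N$, so there is a suitable $k_0$.

Given $q_n$, work in $V[G_{\alpha_n}]$ with $q_n \in G_{\alpha_n}$. For each $k$, the inductive hypothesis gives a good $r_k \leq p_n^k \res \alpha_{n+1}$ in $\bP_{\alpha_{n+1}}/G_{\alpha_n}$. It forces that there is an $(n+1)$-plan below $p_n^k$. Extending $r_k$, we find $C_k \in \cS \cap V$ so that $r_k$ forces that there is such a plan with second component $C_k$. By elementarity we can take $\seq{(r_k,C_k) : k \in \omega} \in N[G_{\alpha_n}]$.

By Lemma~\ref{lem:cover} and since $\cS$ is a P-filter, there are $C \in \cS$ and $f$ in $V$ with $C \setminus f(k) \subseteq C_k$ for all $k$. We can find them in $N[G_{\alpha_n}] \cap V = N$. Choose $k > k_n$ so that $B^* \setminus k \subseteq C$ and $B^* \cap [k,f(k)) = \emptyset$. Then $B^* \setminus k \subseteq C_k$. Let $k_{n+1} = k$.

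Since $r_k \in N$, the Fact gives an $(N,\bP_{\alpha_{n+1}})$-generic $q_{n+1}$ with $q_{n+1} \res \alpha_n = q_n$ that forces $r_{k_{n+1}} \in G_{\alpha_{n+1}}$. In particular $q_{n+1}$ is good. Finally, let $\pi_{n+1} \in N[G_{\alpha_{n+1}}]$ be an $(n+1)$-plan below $p_n^{k_{n+1}}$ with second component $C_{k_{n+1}}$.
\end{proof}

Let $q = \bigcup_n q_n$, and let $G_\alpha \ni q$ be generic. The conditions $p_n = p_n^{k_{n+1}}$ form a decreasing sequence in $M$ below $p$, and $p_n \res \alpha_i \in G_{\alpha_i}$ for all $n$ and $i$. Their supports are contained in $\sup_i \alpha_i$. So, as in the proof that properness is preserved, $p_n \in G_\alpha$ for all $n$. As $p_n \in D_n$, the filter $G_\alpha$ is $M$-generic. By (1),
$$\xi_m \in Y^{c_n} \quad \text{for all } m \in B^* \cap [k_n,k_{n+1}).$$

We check that $c_n \leq_{\mathrm{lex}} c_{n+1} \res n$. For every $m \in B_{n+1}$, some extension of $p_{n+1}^0$ in $\bP_\alpha/G_{\alpha_{n+1}}$ forces in $\bP_\alpha$ that $\xi_m \in \dot Y^{c_{n+1}}$. This condition also belongs to $\bP_\alpha/G_{\alpha_n}$ and extends $p_n^0$. So the set $B(p_n^0, c_{n+1} \res n)$, as computed in $V[G_{\alpha_n}]$, contains $B_{n+1} \in \cS$. Since $p_n^0$ chooses $c_n$, the inequality follows.

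Thus $c_n(i)$ is eventually constant for every $i$, and $Y_i$ contains $\xi_m$ for almost all or for only finitely many $m \in B^*$. So $q$ is good. It forces $p \in \dot G_\alpha$, and any common extension of $q$ and $p$ is as required in $(*)$.
\end{proof}

\begin{cor}\label{cor:many}
Let $\gamma < \omega_2$ and $E \in \cF^+$. There is a P-point $\cW \supseteq \cF|E$ that is forced by $\bP_\gamma$ to generate an ultrafilter.
\end{cor}

\begin{proof}
By $(\dagger)$, each $\cV_\alpha$ is far from all but at most one of the P-points of $V$ that extend $\cF$. By the $\aleph_2$-cc, there are at most $\aleph_1$ possible exceptions for all $\alpha < \gamma$ together. So Lemma~\ref{lem:F}(iii) gives a P-point $\cW \supseteq \cF|E$ that is forced to be far from every $\cV_\alpha$ with $\alpha < \gamma$. Apply Theorem~\ref{thm:preserve} with $\cS = \cW$ and $\xi_m = m$, to models $M$ containing a given condition and a given name for a subset of $\omega$.
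\end{proof}

\section{An ultrafilter that survives}\label{sec:ultrafilter}

In this section filters may be principal. For a filter $\cG$, and filters $\cG_m$ defined for all $m$ in some member of $\cG$, let
$$\lim_{m \to \cG} \cG_m = \{ X \subseteq \omega : \{m : X \in \cG_m\} \in \cG \}.$$
This is a filter, and it is an ultrafilter if $\cG$ and all $\cG_m$ are.

\begin{definition}
We define \emph{schemes} $t$, the associated filters $\cF_t$ and the relation $s \leq t$ by recursion.
\begin{enumerate}
\item Every $k \in \omega$ is a scheme. The filter $\cF_k$ is the principal ultrafilter at $k$, and $s \leq k$ iff $s = k$.
\item A function $t$ with $\dom t \in \cF^+$ whose values are schemes is a scheme. We let
$$\cF_t = \lim_{m \to \cF|\dom t} \cF_{t(m)},$$
and $s \leq t$ iff $s$ is a scheme of this kind with $\dom s \subseteq \dom t$ and $s(m) \leq t(m)$ for all $m \in \dom s$.
\end{enumerate}
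\end{definition}

So a scheme is a countable well-founded tree with positive splitting whose leaves are labelled by natural numbers. By induction, $s \leq t$ implies $\cF_t \subseteq \cF_s$. Schemes and their filters are always computed in $V$.

\begin{lemma}\label{lem:prune}
Let $t$ be a scheme and let $\mathcal{A}$ be a countable family all of whose finite intersections are $\cF_t$-positive. Then there is $s \leq t$ with $\mathcal{A} \subseteq \cF_s$.
\end{lemma}

\begin{proof}
We use induction on $t$, the case $t \in \omega$ being trivial. We may assume that $\mathcal{A}$ is a decreasing sequence $\seq{A_n : n \in \omega}$. The sets $H_n = \{m \in \dom t : A_n \in \cF_{t(m)}^+\}$ are decreasing and $\cF$-positive. Let $H \subseteq H_0$ be a positive pseudointersection of them. For $m \in H$, let $n(m)$ be the largest $n \leq m$ with $m \in H_n$, and choose $s(m) \leq t(m)$ with $A_{n(m)} \in \cF_{s(m)}$. Since $n(m)$ tends to infinity, $s = \seq{s(m) : m \in H}$ works.
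\end{proof}

The following notion lets us prove Theorems~\ref{thm:main} and~\ref{thm:closure} together.

\begin{definition}
Let $\cG \in V$ be a filter, and let $g \colon \omega \to 2^\omega$ and $y \in 2^\omega$ lie in an extension of $V$. We say that $\cG$ \emph{captures $g$ at $y$} if for every $n$ there is $A \in \cG$ so that the closure of $g[A]$ is a countable subset of $[y \res n] = \{z \in 2^\omega : y \res n \subseteq z\}$.
\end{definition}

Here $A$ is a ground model set, and $y$ is uniquely determined. A filter that captures every $g$ generates an ultrafilter, as we see by considering functions with two values.

\begin{lemma}\label{lem:limit}
Let $\cG$ be a P-filter and $\seq{\cG_m : m \in \omega}$ a sequence of filters, both in $V$. Suppose that, in a proper $\omega^\omega$-bounding extension, each $\cG_m$ captures $g$ at $y_m$, and that for every $n$ the value $y_m(n)$ is constant on a set in $\cG$. Then $\lim_{m \to \cG} \cG_m$ captures $g$.
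\end{lemma}

\begin{proof}
Since $\cG$ still generates a P-filter, there is $B \in \cG$ so that $\seq{y_m : m \in B}$ converges to some $y$. By Lemma~\ref{lem:cover}, there is $\seq{A_m : m \in \omega} \in V$ so that $A_m \in \cG_m$ and $\overline{g[A_m]}$ is a countable subset of $[y_m \res m]$. For each $k$, the set $A = \bigcup_{m \in B \setminus k} A_m$ is in $V$ and belongs to $\lim_{m \to \cG} \cG_m$. The closure of $g[A]$ is contained in $\{y\} \cup \bigcup_{m \in B \setminus k} \overline{g[A_m]}$. This set is countable, and it lies in any given neighborhood of $y$ when $k$ is large enough.
\end{proof}

\begin{lemma}\label{lem:stable}
For every scheme $t$ and every $\gamma < \omega_2$, there is in $V$ an ultrafilter extending $\cF_t$ that is forced by $\bP_\gamma$ to capture every $g \colon \omega \to 2^\omega$.
\end{lemma}

\begin{proof}
We use induction on $t$. For $t \in \omega$ take $\cF_t$ itself. Otherwise choose such an ultrafilter $\cW_m \supseteq \cF_{t(m)}$ for each $m \in \dom t$, and choose $\cW \supseteq \cF|\dom t$ by Corollary~\ref{cor:many}. By Lemma~\ref{lem:limit}, $\lim_{m \to \cW} \cW_m$ is as required.
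\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:closure}]
The poset is $\bP_{\omega_2}$. By Lemma~\ref{lem:noP}, it remains to find a filter $\cU \in V$ that contains the cofinite sets and captures every $g$ in the extension.

Let $\seq{X_\eta : \eta < \omega_1}$ enumerate $\mathcal{P}(\omega)$. Fix a $\diamondsuit$-sequence $\seq{Z_\delta : \delta < \omega_1}$ with $Z_\delta \subseteq \delta \times \delta \times 2$ that guesses subsets of $\omega_1 \times \omega_1 \times 2$. We construct schemes $t_\xi$, for $\xi < \omega_1$, so that the filters $\cF_{t_\xi}$ increase. Let $t_0$ be the identity function on $\omega$, so that $\cF_{t_0} = \cF$, and let $t_{\xi+1} = t_\xi$.

At a limit $\delta$ we read off from $Z_\delta$ the sets
$$\mathcal{A}^\delta_\xi = \{X_\eta : (\xi,\eta,0) \in Z_\delta\} \quad \text{and} \quad Y^\delta_\eta = \{\xi : (\xi,\eta,1) \in Z_\delta\}, \qquad \text{for } \xi,\eta < \delta.$$
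We then make the following choices.
\begin{enumerate}[(a)]
\item We choose an increasing sequence $\bar\xi^\delta = \seq{\xi_m : m \in \omega}$ cofinal in $\delta$, so that each $Y^\delta_\eta$ contains almost all or only finitely many of the $\xi_m$. Any cofinal sequence can be thinned out to achieve this.
\item If all finite intersections from $\mathcal{A}^\delta_{\xi_m}$ are $\cF_{t_{\xi_m}}$-positive, we choose by Lemma~\ref{lem:prune} a scheme $s_m \leq t_{\xi_m}$ with $\mathcal{A}^\delta_{\xi_m} \subseteq \cF_{s_m}$. Otherwise $s_m = t_{\xi_m}$.
\item We let $t_\delta = \seq{s_m : m \in E_\delta}$.
\end{enumerate}
For $\xi < \delta$ we have $\cF_{t_\xi} \subseteq \cF_{s_m}$ for almost all $m$, and so $\cF_{t_\xi} \subseteq \cF_{t_\delta}$. Let
$$\cU = \bigcup_{\xi < \omega_1} \cF_{t_\xi}.$$
Note that the construction does not refer to the iteration.

\begin{claim}
Let $\gamma < \omega_2$ and $p \in \bP_\gamma$, and let $\dot g$ be a $\bP_\gamma$-name for a function from $\omega$ to $2^\omega$. Then there are $\delta < \omega_1$ and $q \leq p$ forcing that $\cF_{t_\delta}$ captures $\dot g$.
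\end{claim}

\begin{proof}
For each $\xi < \omega_1$, choose $\cU_\xi \supseteq \cF_{t_\xi}$ by Lemma~\ref{lem:stable}, and let $\dot y_\xi$ name the point at which $\cU_\xi$ captures $\dot g$. Let $\seq{M_i : i < \omega_1}$ be a continuous $\in$-chain of countable elementary submodels of a large $H(\theta)$. Assume that $M_0$ contains the iteration, $\gamma$, $p$, $\dot g$, $\cF$, and the sequences of the $E_\eta$, $X_\eta$, $\cU_\xi$ and $\dot y_\xi$. Let $\seq{Y_\eta : \eta < \omega_1}$ list the subsets of $\omega_1$ in $\bigcup_i M_i$, and put
$$Z = \{(\xi,\eta,0) : X_\eta \in \cU_\xi\} \cup \{(\xi,\eta,1) : \xi \in Y_\eta\}.$$
For club many $\delta$, the model $M = M_\delta$ satisfies
$$M \cap \omega_1 = \delta, \quad M \cap \mathcal{P}(\omega) = \{X_\eta : \eta < \delta\}, \quad M \cap \mathcal{P}(\omega_1) = \{Y_\eta : \eta < \delta\}.$$
Fix such a $\delta$ with $Z_\delta = Z \cap (\delta \times \delta \times 2)$, and let $\cS = \cF|E_\delta$. By (a), $\bar\xi^\delta$ $\cS$-converges over $M$. For $\xi < \delta$ we have $\mathcal{A}^\delta_\xi = \cU_\xi \cap M$. So by (b), $\cU_{\xi_m} \cap M \subseteq \cF_{s_m}$ for every $m$.

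Next we verify the hypothesis of Theorem~\ref{thm:preserve}. Let $\alpha \in M \cap \gamma$ and let $G_\alpha$ be generic over $V$ and over $M$. By $(\dagger)$, there is at most one $\eta < \omega_1$ so that $\cV_\alpha$ is not far from $\cF|E_\eta$. If it exists, it is definable from parameters in $M[G_\alpha]$, so it lies in $M[G_\alpha] \cap \omega_1 = \delta$. Hence $\cV_\alpha$ is far from $\cS$.

Thus $p$ has a good extension $q$. Let $G_\gamma \ni q$ be generic. By elementarity, and since $M[G_\gamma] \cap V = M$, the sets witnessing that $\cU_{\xi_m}$ captures $g$ can be found in $\cU_{\xi_m} \cap M$. So $\cF_{s_m}$ captures $g$ at $y_{\xi_m}$. For every $n$, the set $\{\xi < \omega_1 : y_\xi(n) = 1\}$ belongs to $M[G_\gamma]$. As $G_\gamma$ is good, $y_{\xi_m}(n)$ is constant on a set in $\cS$. By Lemma~\ref{lem:limit}, $\cF_{t_\delta} = \lim_{m \to \cS} \cF_{s_m}$ captures $g$.
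\end{proof}

Every $g$ in $V[G_{\omega_2}]$ appears at some stage $\gamma < \omega_2$, and a countable closed set acquires no new points in larger models. So $\cU$ captures every such $g$. In particular, it generates an ultrafilter in $V[G_{\omega_2}]$, and it is therefore an ultrafilter in $V$. Since CH holds in $V$, it has size $\aleph_1$.
\end{proof}

\section{Coanalytic bases}\label{sec:coanalytic}

We will use the following result, which is \cite[Theorem 1.4]{Schilhan1} in the form in which it is proved there.

\begin{fact}
If $\cU$ is a $\Delta^1_2$ ultrafilter, then the Fubini product $\cU \otimes \cU$ has a $\Pi^1_1$ base.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:pi11}]
We carry out the construction in $L$. Use the enumerations given by $<_L$ and a $\diamondsuit$-sequence that is $\Sigma_1$-definable over $L_{\omega_1}$, such as Jensen's. In the constructions of $\cF$, of the sets $E_\delta$ and of the schemes $t_\xi$, always make the $<_L$-least choice. All definability below is over $L_{\omega_1}$ and without parameters.

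Each step in the construction of $\cF$ picks a hereditarily countable object with a $\Delta_1$ property, so $\eta \mapsto B_\eta$ is $\Sigma_1$. Moreover $\cF^+$ is $\Delta_1$. Namely, if $\eta$ is the index of the constant sequence with value $X$, then $X \in \cF^+$ iff $X \cap B_\eta$ is infinite. It follows that $\delta \mapsto E_\delta$ is $\Sigma_1$. By recursion, the relations ``$t$ is a scheme'', ``$s \leq t$'' and ``$X \in \cF_t$'' are $\Delta_1$. So the requirements (a)--(c) in the construction of $\cU$ are $\Delta_1$, and both $\xi \mapsto t_\xi$ and $\cU$ are $\Sigma_1$.

Hence $\cU$ is a $\Sigma^1_2$ set in $L[G_{\omega_2}]$. The ultrafilter $\cU'$ that it generates is then $\Sigma^1_2$ as well. It is even $\Delta^1_2$, since $X \notin \cU'$ iff $\omega \setminus X \in \cU'$. By the Fact, $\cU' \otimes \cU'$ has a $\Pi^1_1$ base. By Lemma~\ref{lem:cover}, it is generated by its constructible members, so it has character $\aleph_1$.
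\end{proof}

For the last theorem, recall that the reaping number $\mathfrak{r}$ is the least size of a family of infinite sets so that for every $Y \subseteq \omega$, some member is almost contained in $Y$ or in $\omega \setminus Y$. The argument is the usual one for splitting interval partitions (compare \cite{KW}).

\begin{proof}[Proof of Theorem~\ref{thm:zfc}]
Suppose that $\kappa < \mathfrak{d}$ and that the union of the Borel sets $\mathcal{B}_i$, $i < \kappa$, is an ultrafilter. Each $\mathcal{B}_i$ generates an analytic filter, which is meager. By Talagrand's theorem \cite{Talagrand}, there is an interval partition $\Pi_i$ so that every member of $\mathcal{B}_i$ meets almost all intervals of $\Pi_i$. As $\kappa < \mathfrak{d}$, there is an interval partition $\seq{I_n : n \in \omega}$ so that each set
$$R_i = \{n \in \omega : I_n \text{ contains an interval of } \Pi_i\}$$
is infinite. Given $Y \subseteq \omega$, either $\bigcup_{n \in Y} I_n$ or its complement lies in some $\mathcal{B}_i$. Then $R_i \subseteq^* Y$ or $R_i \subseteq^* \omega \setminus Y$. So $\mathfrak{r} \leq \kappa < \mathfrak{d}$. Aubrey \cite{Aubrey} proved that $\min\{\mathfrak{u},\mathfrak{d}\} \leq \mathfrak{r}$, and thus $\mathfrak{u} \leq \kappa$.

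If there is a $\mathbf{\Pi}^1_1$ ultrafilter base, then the ultrafilter it generates is $\mathbf{\Sigma}^1_2$ and hence a union of $\aleph_1$ Borel sets. So either $\mathfrak{d} = \aleph_1$ or $\mathfrak{u} = \aleph_1 < \mathfrak{d}$. In the first case there is a Q-point (see \cite{HvM}), and in the second there is a P-point by \cite{Ketonen}.
\end{proof}

In our model $\mathfrak{c} = \aleph_2$, whereas the nonexistence of P-points alone is consistent with an arbitrarily large continuum \cite{CG}.

\begin{quest}
Is it consistent that $\mathfrak{u} = \aleph_1$, $\mathfrak{c} > \aleph_2$ and there are no P-points? Can there be a $\Pi^1_1$ ultrafilter base in such a model?
\end{quest}

\end{document}
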